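\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\en}{\mathcal{E}}

\begin{document}

\title{Subdegree growth and entropy in simple locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-discrete, compactly generated, topologically simple, totally disconnected locally compact group has subdegrees of exponential growth. When the local growth of the group is superlinear, we show that this growth is achieved by every invariant random walk of finite entropy, whose Poisson boundary is therefore nontrivial.

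As an application, we obtain gap theorems for commensurated subgroups of simple groups and for primitive permutation groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compactly generated totally disconnected locally compact (tdlc) group, $U$ a compact open subgroup, and $S$ a compact symmetric generating subset containing $1$. The orbits of $U$ on $G/U$ are finite, and their cardinals are called {\bf subdegrees}. We measure them by the subadditive function
\[\ell(n)=\max_{g\in S^n}\,\log\,[U:U\cap gUg^{-1}].\]
We say that $G$ has {\bf exponential subdegree growth} if $\ell(n)/n$ has a positive limit, and {\bf subexponential subdegree growth} otherwise. This does not depend on $U$ or $S$. Along the powers of a single element, the corresponding limit is the logarithm of Willis' scale \cite{Mo}. So we are dealing with a joint version of the scale.

By a theorem of Schlichting and Bergman--Lenstra \cite{Sch,BL}, $\ell$ is bounded if and only if $G$ has a compact open normal subgroup. A conjecture of Trofimov predicted that this is the case whenever $G$ has subexponential volume growth. Cornulier \cite{Cor} disproved it with wreath products over the Grigorchuk group; in these examples $\ell$ is unbounded and sublinear. They all have an infinite discrete quotient, and he asked whether this can be avoided.

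This leads to the class $\SSS$ of non-discrete, compactly generated, topologically simple tdlc groups. Caprace, Reid and Willis \cite{CRW} proved that a group in $\SSS$ is non-amenable as soon as its centralizer lattice is nontrivial. For an arbitrary group in $\SSS$, it is unknown whether it is non-amenable, and whether it has an element of nontrivial scale \cite{CM2}. We prove the joint version of the latter property.

\begin{thm}\label{main}
Every group in $\SSS$ has exponential subdegree growth.
\end{thm}

\begin{cor}\label{quot}
Every non-compact, compactly generated tdlc group of subexponential subdegree growth has an infinite discrete quotient.
\end{cor}

Nothing is assumed about volume growth or amenability. Here are some consequences, proved in \S\ref{appli}.

\begin{itemize}[leftmargin=*]
\item Let $\Lambda$ be a commensurated subgroup of infinite index in a finitely generated group $\Gamma$. If $[\Lambda:\Lambda\cap g\Lambda g^{-1}]$ is subexponential in the length of $g$, then some finite index subgroup of $\Lambda$ lies in a normal subgroup of infinite index of $\Gamma$. In particular, if $\Gamma$ is simple or just infinite, then $\Lambda$ is finite.

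\item In a primitive permutation group with finite subdegrees, either the point stabilizers are finite, or the largest subdegree at distance at most $n$ in an orbital graph grows exponentially with $n$. The same holds for a vertex-transitive, locally primitive group of automorphisms of a connected locally finite graph.

\item Subdegrees are bounded by volumes of balls. So groups of subexponential volume growth are covered, and we get negative answers to \cite[Question 5.2(1)]{Cor} and \cite[Question 3.9]{Cap}.
\end{itemize}

Our second result says that the exponential growth is typical. Let $U_n$ be the pointwise stabilizer of the $n$-ball around the base vertex of a Cayley--Abels graph with vertex set $G/U$. The {\bf local growth} is the function $f(n)=\log[U:U_n]$. For groups in $\SSS$ it is at least linear. It is linear for simple algebraic groups over local fields, and exponential for the full automorphism group of a regular tree of degree at least 3.

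\begin{thm}\label{entropy}
Let $G\in\SSS$, and assume that $f(n)/n\to\infty$. Let $(X_t)$ be an irreducible $G$-invariant Markov chain on $G/U$, started at the base point, such that $X_1$ has finite entropy. Then
\[\lim_{t\to\infty}\frac1t\,\E\log\#(U\cdot X_t)>0.\]
In particular, the chain has positive asymptotic entropy and non-constant bounded harmonic functions.
\end{thm}

The chain need not be symmetric or have finite range. A $\sigma$-compact locally compact group is amenable if and only if it has a random walk with trivial Poisson boundary, possibly of infinite entropy \cite{Ros,KV}. So Theorem \ref{entropy} is the finite entropy part of the amenability problem, for groups of superlinear local growth. We do not settle the amenability problem itself, and we were unable to remove the assumption on $f$; see Question \ref{open}.

\medskip

\noindent {\bf Outline.}
\begin{itemize}
\item In \S\ref{conj} we show that simplicity forces conjugacy classes to be large in the finite groups $U/U_n$.
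\item In \S\ref{poly} we treat polynomial local growth. The argument is an asymptotic form of the exclusion of abelian locally normal subgroups in \cite{CRW}.
\item In \S\ref{filt} we show that if the local growth is faster, then filtrations of $U$ have energy bounded below. This is a form of transience.
\item In \S\ref{walk} we deduce the statement on random walks. The model is the case of lamplighter groups over a transient base \cite{KV,Er}, with a CAT(0) space in place of the Dirichlet space.
\item In \S\ref{appli} we prove the results above and state some questions.
\end{itemize}

\section{Conjugacy classes in simple groups}\label{conj}

Until the end of \S\ref{walk}, $G$ is a group in $\SSS$, and $X$ is a Cayley--Abels graph of $G$, of degree $D$, with base vertex $o$ and $U=G_o$. The graph is infinite and the action is faithful. We write $|x|$ for the distance from $o$ to $x$, set $|g|=|go|$, and take $S=\{g:|g|\le1\}$. Let $G_{x,n}$ be the pointwise stabilizer of the $n$-ball around $x$, so $U_n=G_{o,n}$.

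Being simple, $G$ is unimodular. So the mass transport principle holds: $\sum_xF(o,x)=\sum_xF(x,o)$ for every $G$-invariant $F\ge0$. For compact open subgroups $A,B$, let $v(A)$ be the logarithm of the Haar measure of $A$, with $v(U)=0$, and put
\[\rho(A,B)=\log[A:A\cap B]=v(A)-v(A\cap B).\]
This is non-decreasing in $A$, non-increasing in $B$, and satisfies the triangle inequality. We have $\rho(U,G_x)=\rho(G_x,U)=\log\#(U\cdot x)\le\ell(|x|)$.

If $U_n=U_{n+1}$, then $U_n=G_{x,n}$ for every neighbor $x$ of $o$, so $U_n$ is normal in $G$, which is impossible. Hence $f(n)\ge n\log2$.

We will often use the following remark. Let $H$ be a subgroup of $U_j$ not included in $U_{j+1}$. Walking from $o$ towards a vertex at distance $j+1$ that is moved by $H$, we find a vertex $y$ with
\begin{equation}\label{exit}|y|\le j,\qquad H\subset G_y,\qquad H\not\subset G_{y,3}.\end{equation}

\begin{lem}\label{gen}
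There is an integer $c$ such that for every $z\in U\smallsetminus U_3$, there exist $g_1,\dots,g_c\in G$ with $|g_i|\le c$ and the following property. Setting $z_i=g_izg_i^{-1}$, every neighbor of $o$ is the image of $o$ by a word of length at most $c$ in the $z_i^{\pm1}$.
\end{lem}
\begin{proof}
The normal closure of $z$ is dense, hence transitive on $X$. So suitable elements and words exist, for some $c$ depending on $z$. They remain suitable on a neighborhood of $z$, and $U\smallsetminus U_3$ is compact.
\end{proof}

Since $z_i$ fixes $g_io$, we have $|z_i^{\pm1}|\le2c$. So all subwords of these words move $o$ by at most $b:=2c^2$.

\begin{lem}\label{cent}
If $a\in U$ satisfies $a^{-1}z_ia\in z_iU_{n+b}$ for all $i$, then $a\in U_n$.
\end{lem}
\begin{proof}
Let $w$ be one of the words. Then $a^{-1}wa$ is obtained from $w$ by inserting elements of $U_{n+b}$ between the letters. Moving them to the right conjugates them by subwords of $w$. So $a^{-1}wa\in wU_n$, that is, $w^{-1}aw\in aU_n$.

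Suppose that $a\in U_j\smallsetminus U_{j+1}$ with $j<n$. Then $a\notin G_{x,j}$ for some neighbor $x$ of $o$. Choosing $w$ with $wo=x$, we get $w^{-1}aw\notin U_j$. This contradicts $aU_n\subset U_j$.
\end{proof}

\begin{lem}\label{thick}
Let $V$ be an open subgroup of $U$ and $z\in U\smallsetminus U_3$. Let $\nu$ be the number of cosets of $U_{n+b+c}$ that contain a $V$-conjugate of $z$. Then
\[\log\nu\ge f(n)/c-\rho(U,V)-\ell(c).\]
In particular, the same lower bound holds for $\rho(H,U_{n+b+c})$ whenever $H$ is an open subgroup of $U$ normalized by $V$ and not included in $U_3$.
\end{lem}
\begin{proof}
Let $U$ act on $G/U_{n+b}$ by conjugation, and let $A_i$ be the stabilizer of $z_iU_{n+b}$. By Lemma \ref{cent}, $f(n)\le\sum_i\log[U:A_i]$. Put $V_i=U\cap g_iVg_i^{-1}$, so that $\log[U:V_i]\le\ell(c)+\rho(U,V)$. Since $g_i^{-1}U_{n+b}\,g_i$ includes $U_{n+b+c}$, the $V_i$-orbit of $z_iU_{n+b}$ has at most $\nu$ elements. Hence $[U:A_i]\le\nu\,[U:V_i]$, and the result follows.
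\end{proof}

\section{Polynomial local growth}\label{poly}

\begin{prop}\label{polyprop}
If $f(n)\le n^3$ for infinitely many $n$, then $\liminf f(n)/\ell(n)<\infty$.
\end{prop}

We call a finite group {\bf semisimple} if it is a direct product of non-abelian simple groups. We need two results on finite groups.
\begin{itemize}
\item A solvable group of composition length $n$ has derived length $O(\log(n+1))$ \cite{Gl}.
\item A primitive group of degree $k$ whose composition factors have order at most $m$ has order at most $k^{C(m)}$ \cite{BCP}.
\end{itemize}

\begin{lem}\label{series}
Let $Q$ be a finite group whose composition factors have order at most $m$. Then $Q$ has a series of normal subgroups, with abelian or semisimple factors, of length at most $C\log(2+\log\#Q)$, where $C$ only depends on $m$.
\end{lem}
\begin{proof}
Direct products of an abelian and a semisimple group form a class stable under normal subgroups, quotients and subdirect products. So a finite group has a smallest normal subgroup with quotient in this class. Iterating yields a characteristic series, and it is enough to bound its length $\lambda$. Note that $\lambda$ is subadditive under extensions and does not increase on normal subgroups. On a subdirect product it is the maximum over the factors.

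A permutation group of degree $k$ with composition factors of order at most $m$ has $\lambda\le C\log k$. For primitive groups this follows from \cite{BCP}. For a transitive group with minimal blocks of size $k_1$, the kernel of the action on blocks is a subdirect product of normal subgroups of primitive groups of degree $k_1$, and we conclude by induction. An intransitive group is a subdirect product of transitive ones.

The solvable radical $R$ of $Q$ is handled by \cite{Gl}. The group $Q/R$ permutes the simple factors of its socle, whose number is at most $\log\#Q$. The kernel of this action is a subdirect product of groups of bounded order. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{polyprop}]
Suppose by contradiction that $f(n)/\ell(n)\to\infty$.

\smallskip
\emph{Step 1: choice of a scale.} Let $N$ be large with $f(N)\le N^3$. The composition factors of $U/U_N$ have order at most $D!$. Lemma \ref{series} yields normal subgroups
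\[U=H_0\supset H_1\supset\dots\supset H_k=U_N,\qquad k=O(\log N),\]
with abelian or semisimple factors. Let $n_j$ be the largest integer such that $H_j\subset U_{n_j}$; thus $n_0=0$ and $n_k=N$.

Call $n$ {\bf steep} if $n_j\le2n$ and $n_{j+1}\ge n_j+\eta n$ for some $j$. If $n\le N/2$ is not steep, then $[n,2n)$ contains at least $\lfloor1/\eta\rfloor$ of the $n_j$. So we can fix $\eta>0$, independent of $N$, such that at most $\frac14\log_2N$ powers of $2$ up to $N/2$ fail to be steep.

Call $r=2^i$ {\bf regular} if $f(2^mr)\le B^mf(r)$ whenever $r\le2^mr\le N$. The non-regular exponents $i$ are covered by disjoint intervals $[i,i+m)$, on each of which $f$ is multiplied by more than $B^m$. So we can fix $B$, independent of $N$, such that there are at most $\frac14\log_2N$ of them.

Let $T$ be a power of 2. For $N$ large, there is thus a regular $r\in[N^{1/4},N/2T]$ such that $Tr$ is steep. Since $\ell(2Tr)\le2T\ell(r)$, we also have $\ell(2Tr)\le f(r)/T$ for $N$ large. Take $j$ as in the definition of steepness, and $y$ given by (\ref{exit}) for $H_j$. Conjugate $H_{j+1}\subset H_j\subset U\cap G_y$ by an element mapping $y$ to $o$.

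Letting $T\to\infty$, we obtain a sequence of integers $r\to\infty$ and of open subgroups $H'\subset H\subset V\subset U$ such that:
\begin{itemize}
\item $H$ and $H'$ are normal in $V$, and $H/H'$ is abelian or semisimple;
\item $H\not\subset U_3$ and $H'\subset U_{\lceil\eta Tr\rceil}$;
\item $\rho(U,V)=o(f(r))$, and $\ell(mr)=o(f(r))$ for every fixed $m$;
\item $f(2^mr)\le B^mf(r)$ whenever $1\le2^m\le T$.
\end{itemize}
From now on all objects depend on $T$, which we omit from the notation.

\smallskip
\emph{Step 2: the semisimple case.} Suppose that $H/H'$ is semisimple and $T$ is large. The image of $H$ in $U/U_{2r}$ is a product of at most $f(2r)$ simple groups of order at most $D!$, which are permuted by $V$. One of them has nontrivial image in $U/U_3$. So there is $z\in H\smallsetminus U_3$ whose $V$-conjugates meet at most $D!\,f(2r)$ cosets of $U_{2r}$. By Lemma \ref{thick},
\[\log\big(D!\,Bf(r)\big)\ge f(r)/c-o(f(r)),\]
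which is absurd. So we can assume that $H/H'$ is always abelian.

\smallskip
\emph{Step 3: a density.} Fix a non-principal ultrafilter; limits and statements are understood along it. Call $g\in G$ {\bf near} if $|g|=O(r)$. For an open subgroup $A$ of a conjugate of $U$ by a near element, and for $m\ge1$, put
\[\delta_m(A)=\lim\rho(A,U_{mr})/f(r),\qquad F(m)=\delta_m(U).\]
The function $F$ is non-decreasing and polynomially bounded. So there are integers $m_i>i$ with $F(m_i+i)/F(m_i-i)\to1$. Let $\delta(A)\in[0,1]$ be the limit of $\delta_{m_i}(A)/F(m_i)$ along a non-principal ultrafilter on the indices $i$.

Call an index {\bf negligible} if its logarithm is $o(f(r))$. Passing to a subgroup of negligible index does not change $\delta$. Neither does conjugating by a near element $g$, since $U_{n+|g|}\subset g^{-1}U_ng\subset U_{n-|g|}$. By Lemma \ref{thick}, $\delta(H)\ge1/c$.

For a finite family $\Sigma$ of near elements, of cardinal independent of $T$, put
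\[V_\Sigma=U\cap\bigcap_{g\in\Sigma}gVg^{-1},\qquad L_\Sigma=\prod_{g\in\Sigma}(gHg^{-1}\cap V_\Sigma).\]
Then $V_\Sigma$ has negligible index in $U$, and the factors of $L_\Sigma$ are normal in $V_\Sigma$. We claim that if $h$ is near and $h\Sigma\subset\Sigma'$, then
\begin{equation}\label{negl}hL_\Sigma h^{-1}\cap L_{\Sigma'}\ \text{ has negligible index in }\ hL_\Sigma h^{-1}.\end{equation}
Indeed, intersecting the factors of $hL_\Sigma h^{-1}$ with $V_{\Sigma'}$ has negligible index in each of them, and the resulting subgroups lie in $L_{\Sigma'}$. It remains to use the inequality $[A_1A_2:A_1'A_2']\le[A_1:A_1'][A_2:A_2']$, valid for open subgroups $A_i'\subset A_i$ when both products are groups.

Let $\sigma=\sup_\Sigma\delta(L_\Sigma)$, so that $\sigma\ge1/c$. Fix $0<\varepsilon<1/(c^2+c)$, and choose $L=L_\Sigma$ with $\delta(L)\ge\sigma-\varepsilon$.

\smallskip
\emph{Step 4: the abelian case.} Call a subgroup {\bf invisible} if it is included in $U_{mr}$ for every fixed $m$. The group $L$ is not invisible, since $\delta(L)>0$. Modulo $U_{mr}$, it is a product of $\#\Sigma$ abelian normal subgroups of $V_\Sigma$, hence is nilpotent of class at most $\#\Sigma$. So some term $Z$ of the lower central series of $L$ is not invisible, while $[Z,L]$ is invisible.

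By (\ref{exit}), there are $z'\in Z$ and a near element $h$ such that $z=hz'h^{-1}$ belongs to $U\smallsetminus U_3$. Take $g_i$ and $z_i$ from Lemma \ref{gen}. Put $h_i=g_ih$, so that $z_i=h_iz'h_i^{-1}$, and set
\[M=L_{h_1\Sigma\cup\dots\cup h_c\Sigma},\qquad L_i=h_iLh_i^{-1}\cap M.\]
We have $\delta(M)\le\sigma$, and $\delta(L_i)\ge\sigma-\varepsilon$ by (\ref{negl}).

Fix $m\ge2$. Since $[Z,L]$ is invisible, $a^{-1}z_ia\in z_iU_{mr}$ for all $a\in L_i$. Since $|z_i|\le2c$, it follows that $a^{-1}z_ia\in z_iU_{mr-2c}$ for all $a\in L_iU_{mr}$. By Lemma \ref{cent}, $\bigcap_iL_iU_{mr}$ is included in $U_{(m-1)r}$. Bounding its index in $MU_{mr}$, we get
\[\rho(M,U_{(m-1)r})\le\sum_{i=1}^c\big(\rho(M,U_{mr})-\rho(L_i,U_{mr})\big).\]
In the limit, $\delta(M)\le\sum_i(\delta(M)-\delta(L_i))\le c\varepsilon$. This contradicts $\delta(M)\ge1/c-\varepsilon$.
\end{proof}

\section{Filtrations}\label{filt}

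A {\bf filtration} is a non-decreasing, right-continuous family $\varphi=(\varphi_s)_{0\le s<1}$ of compact open subgroups of $G$, taking finitely many values. For two filtrations, define
\[d(\varphi,\psi)^2=2\iint_{0<s<t<1}\big(\rho(\varphi_s,\psi_t)+\rho(\psi_s,\varphi_t)\big)\,ds\,dt.\]
This is invariant under conjugation. Let $P$ be a compact open subgroup and $P'$ an open normal subgroup of $P$. We denote by $\FF(P,P')$ the set of filtrations by normal subgroups of $P$ that include $P'$. Viewing $P$ as a constant filtration, we have, for $\varphi\in\FF(P,P')$,
\begin{equation}\label{norm}d(\varphi,P)^2=v(P)-2\int_0^1s\,v(\varphi_s)\,ds.\end{equation}

The first assertion of the next lemma is a known property of modular lattices \cite{Cornut,CCHO}. We include the proof because it also yields the second one, in which $V$ is not assumed to be normal.

\begin{lem}\label{cat}
The space $(\FF(P,P'),d)$ is compact and CAT(0). For every compact open subgroup $V$ of $G$, the function $\varphi\mapsto\int_0^1\rho(\varphi_s,V)\,ds$ is continuous and convex on it.
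\end{lem}
\begin{proof}
Given $\varphi$ and $\psi$, put $\varphi_1=\psi_1=P$. Let $\omega$ be the finitely supported measure on $[0,1]^2$ with
\[\omega([0,s]\times[0,t])=v(\varphi_s\cap\psi_t)-v(P').\]
Then $\rho(\varphi_s,\psi_t)=\omega([0,s]\times(t,1])$, whence $d(\varphi,\psi)^2=\int(x-y)^2\,d\omega(x,y)$. For $\tau\in[0,1]$, define
\[\chi^\tau_s=\prod_{(1-\tau)x+\tau y\le s}(\varphi_x\cap\psi_y).\]
Two chains in a modular lattice generate a distributive sublattice. So the measure attached to $(\chi^\tau,\chi^{\tau'})$ is the image of $\omega$ under the two corresponding linear forms. It follows that $d(\chi^\tau,\chi^{\tau'})=|\tau-\tau'|\,d(\varphi,\psi)$, that $\int v(\chi^\tau_s)\,ds$ is affine in $\tau$, and that
\begin{equation}\label{par}d(\chi^\tau,P)^2=(1-\tau)\,d(\varphi,P)^2+\tau\,d(\psi,P)^2-\tau(1-\tau)\,d(\varphi,\psi)^2.\end{equation}

The group $\chi^\tau_s\cap V$ includes the result of the same construction applied to $\varphi\cap V$ and $\psi\cap V$ in $\FF(P\cap V,P'\cap V)$. Hence
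\begin{equation}\label{conc}\int v(\chi^\tau_s\cap V)\,ds\ge(1-\tau)\int v(\varphi_s\cap V)\,ds+\tau\int v(\psi_s\cap V)\,ds.\end{equation}
This is the required convexity.

Expanding $(x-y)^2$, we get, for $\theta\in\FF(P,P')$,
\begin{multline*}d(\theta,\varphi)^2=d(\theta,P)^2+d(\varphi,P)^2\\-2\iint_{[0,1]^2}\big(v(P)-v(\theta_s)-v(\varphi_t)+v(\theta_s\cap\varphi_t)\big)\,ds\,dt.\end{multline*}
With (\ref{par}) and (\ref{conc}), this gives
\[0\le d(\theta,\chi^\tau)^2\le(1-\tau)\,d(\theta,\varphi)^2+\tau\,d(\theta,\psi)^2-\tau(1-\tau)\,d(\varphi,\psi)^2.\]
Optimizing in $\tau$ yields the triangle inequality, and the displayed inequality is then the CAT(0) condition. Finally, the space is a finite union of simplices, one for each maximal chain of normal subgroups of $P/P'$. This gives compactness and continuity.
\end{proof}

Call $\varphi$ {\bf normal} if every $\varphi_s$ is a normal subgroup of $U$. For a normal subgroup $K$ of $U$ and a vertex $x=go$, we write $K^x=gKg^{-1}$; this also defines $\varphi^x$. The {\bf energy} of a normal filtration is
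\[\en(\varphi)=\max_{|x|=1}d(\varphi,\varphi^x)^2.\]

\begin{lem}\label{path}
If $\varphi$ is normal, $|y|\le n$ with $n\ge1$, and $0\le s<s'<1$, then
\[\rho(\varphi_s,\varphi^y_{s'})\le2n^2\,\en(\varphi)/(s'-s)^2.\]
\end{lem}
\begin{proof}
Let $x,x'$ be equal or adjacent. The function $\Phi(\tau)=\int_0^{1-\tau}\rho(\varphi^x_a,\varphi^{x'}_{a+\tau})\,da$ is non-increasing, and $2\int\Phi\le\en(\varphi)$. So $\Phi(\tau)\le\en(\varphi)/2\tau$.

Take a path $o=x_0,\dots,x_n=y$, with repetitions allowed, and $\tau=(s'-s)/2n$. For $s\le a\le(s+s')/2$, we have
\[\rho(\varphi_s,\varphi^y_{s'})\le\sum_{i=0}^{n-1}\rho\big(\varphi^{x_i}_{a+i\tau},\varphi^{x_{i+1}}_{a+(i+1)\tau}\big).\]
Integrating in $a$ gives the result.
\end{proof}

\begin{prop}\label{hardy}
Assume that $f(n)\ge n^3$ for all large $n$. Then the energies of normal filtrations by subgroups of $U_3$ have a positive lower bound.
\end{prop}
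\begin{proof}
For such a filtration $\varphi$, let $s(n)$ be the least $s$ such that $\varphi_s\not\subset U_n$, or $1$ if there is none. This is non-increasing in $n$. We have $s(3)=1$, and $s(n)=0$ for large $n$ since $\varphi_0\ne1$.

Let $n\ge3$, and suppose that $s=s(2n)<s'<s(n)$. By (\ref{exit}), there is a vertex $y$ with $|y|\le2n$ such that $\varphi_s$ is included in $G_y$ but not in $G_{y,3}$. It is normalized by $U\cap G_y$, and $\varphi^y_{s'}\subset G_{y,n}$. Applying Lemma \ref{thick} at $y$, we get, for $n\ge b+c$,
\[\rho(\varphi_s,\varphi^y_{s'})\ge f(n-b-c)/c-\ell(2n)-\ell(c).\]
In any case the left-hand side is at least $\log2$. Since $\ell$ is at most linear, it is therefore at least $c'n^3$, where $c'>0$ depends neither on $n$ nor on $\varphi$.

By Lemma \ref{path}, $s(n)-s(2n)\le C\sqrt{\en(\varphi)/n}$. Summing over $n=3\cdot2^j$, we obtain $1\le C'\sqrt{\en(\varphi)}$.
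\end{proof}

\section{Random walks}\label{walk}

\begin{prop}\label{recur}
Let $(X_t)$ be an irreducible $G$-invariant Markov chain on $X$, with $X_0=o$ and $\E\rho(U,G_{X_1})<\infty$. If $\E\rho(U,G_{X_t})=o(t)$, then there are normal filtrations by subgroups of $U_3$ with arbitrarily small energy.
\end{prop}

Let $p$ be the transition kernel. Replacing it with a power of $(\mathrm{id}+p)/2$, we can suppose that $p(x,x')>0$ whenever $x,x'$ are equal or adjacent. For a compact open subgroup $K$ and $\tau\ge0$, put
\[F_{t,\tau}(K)=\E\rho(K,G_{X_t})-\tau\,v(K).\]
The plan is to show that the infimum of $F_{t,\tau}$, averaged over $\tau$, increases at each step by the energy of a suitable filtration.

The next lemma is what allows chains of infinite range. Its proof is an entropy form of the convolution argument used for extremizers of Brascamp--Lieb inequalities, which is due to K.~Ball; see \cite{BCCT}.

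\begin{lem}\label{normal}
Among subgroups $K$ with $U_n\subset K\subset U$, the minimum of $F_{t,\tau}$ is attained by a normal subgroup of $U$.
\end{lem}
\begin{proof}
The finite group $Q=U/U_n$ acts on the set of $U_n$-orbits in $X$. Let $\xi$ be the $U_n$-orbit of $X_t$; its law is $Q$-invariant. For a $Q$-valued random variable $g$ independent of $\xi$, put
\[\Phi(g)=\mathsf{H}(g\xi\mid\xi)-\tau\,\mathsf{H}(g),\]
where $\mathsf{H}$ is the Shannon entropy. If $g$ is uniform on $K/U_n$, then $\Phi(g)$ differs from $F_{t,\tau}(K)$ by a constant independent of $K$. As a function of the law of $g$, $\Phi$ is continuous and invariant under left and right translations.

Let $g,h,\xi$ be independent. Since $h\xi$ has the law of $\xi$, we have
\[\mathsf{H}(h\xi\mid\xi)+\mathsf{H}(g\xi\mid\xi)\ge\mathsf{H}(h\xi,gh\xi\mid\xi)\ge\mathsf{H}(gh\xi\mid\xi)+\mathsf{H}(h\xi\mid gh,\xi).\]
Also $\mathsf{H}(g)+\mathsf{H}(h)=\mathsf{H}(gh)+\mathsf{H}(h\mid gh)$. So $\Phi(g)+\Phi(h)$ is at least $\Phi(gh)$ plus the mean of $\Phi$ over the conditional laws of $h$ given $gh$. Hence the laws minimizing $\Phi$ are stable under convolution.

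Take a minimizing law whose support has maximal size, and translate it so that the support contains $1$. Convolving it with its conjugates, we see that its support is a normal subgroup. Its convolution powers converge to the uniform law on this subgroup, which is thus a minimizer.
\end{proof}

\begin{lem}\label{deep}
For every $R\ge2$ there exist $R'$, $t_0$ and $\kappa>0$ with the following property. If $t\ge t_0$, $\tau\le\kappa$, and $K$ is an open normal subgroup of $U$ not included in $U_{2R}$, then $F_{t,\tau}(K\cap U_{R'})<F_{t,\tau}(K)$.
\end{lem}
\begin{proof}
Put $t_0=c+2R$ and $R'=t_0+b$. Choose $z\in K\smallsetminus U_{2R}$. By (\ref{exit}) and Lemma \ref{gen}, there are $h_1,\dots,h_c$ with $|h_i|\le t_0$ such that words of length at most $c$ in the $h_iz^{\pm1}h_i^{-1}$ map $o$ to all its neighbors, through vertices of the $b$-ball.

Since $h_iU_{R'}h_i^{-1}$ fixes this ball, a subgroup meeting all the sets $h_izU_{R'}h_i^{-1}$ is transitive on $X$. In particular it is not a vertex stabilizer. Let $Y$ be the set of vertices $y$ such that $G_y\cap zU_{R'}=\emptyset$. We have shown that $X=\bigcup_ih_iY$.

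So for some $i$, the chain started at $h_i^{-1}o$ lies in $Y$ at time $t-t_0$ with probability at least $1/c$. Therefore
\[\PP(X_t\in Y)\ge\pi:=\frac1c\min_{|x|\le t_0}p^{t_0}(o,x)>0.\]
For every vertex $y$ we have
\[\rho(K,G_y)-\rho(K\cap U_{R'},G_y)=\log\big[K:(K\cap G_y)(K\cap U_{R'})\big],\]
and this is at least $\log2$ if $y\in Y$. Since $v(K)-v(K\cap U_{R'})\le f(R')$, any $\kappa<\pi\log2/f(R')$ works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recur}]
Put $q_x=p(x,o)$. By mass transport, $q$ is a probability measure, $\sum_xq_x\,\rho(G_x,U)<\infty$, and
\begin{equation}\label{step}F_{t+1,\tau}(K)=\sum_xq_x\,F_{t,\tau}(K^x)\end{equation}
for every open normal subgroup $K$ of $U$.

Fix $R\ge2$, and take $R',t_0,\kappa$ from Lemma \ref{deep}. Let $m_t(\tau)$ be the infimum of $F_{t,\tau}$ over all open subgroups of $U$. Set
\[J_t(\varphi)=\int_0^1F_{t,\kappa s}(\varphi_s)\,ds,\qquad j_t=\int_0^1m_t(\kappa s)\,ds.\]
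Then $0\le j_t\le\E\rho(U,G_{X_t})=o(t)$.

\smallskip
\emph{A minimizing filtration.} Fix $t\ge t_0$ and $n\ge R'$, and minimize $F_{t+1,\tau}$ over the normal subgroups of $U$ including $U_n$. On normal subgroups, $v$ is modular and $\rho(\cdot,V)$ is submodular. So for $\tau<\tau'$, dropping the index $t+1$,
\[F_\tau(K\cap K')+F_{\tau'}(KK')\le F_\tau(K)+F_{\tau'}(K')-(\tau'-\tau)\,\rho(K,K').\]
Hence every minimizer for $\tau$ is included in every minimizer for $\tau'$. So there is a normal filtration $\varphi$ such that $\varphi_s$ is a minimizer for $\tau=\kappa s$, for all but finitely many $s$.

By Lemma \ref{deep}, $\varphi$ consists of subgroups of $U_{2R}$. Given $\varepsilon>0$, Lemma \ref{normal} and dominated convergence allow us to choose $n$ so that $J_{t+1}(\varphi)\le j_{t+1}+\varepsilon$.

\smallskip
\emph{Long steps.} For any vertex $x$, we compare $\varphi^x_s$ with $\varphi^x_s\cap U$. Intersecting does not increase $\rho(\cdot,G_{X_t})$, and decreases $v$ by at most $\rho(G_x,U)$. Hence
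\[J_t(\varphi^x)\ge j_t-\kappa\,\rho(G_x,U).\]

\smallskip
\emph{Short steps.} For $|x|\le R$, the filtration $\varphi^x$ belongs to $\FF(U_R,U_{n+R})$. By (\ref{norm}) and Lemma \ref{cat}, on this space $J_t$ is the sum of a continuous convex function and of $\frac\kappa2d(\cdot,U_R)^2$. Let $\bar\varphi$ be the barycenter of these $\varphi^x$, with weights proportional to $q_x$. Jensen's inequality and the variance inequality in CAT(0) spaces \cite{St} give
\[\sum_{|x|\le R}q_x\,J_t(\varphi^x)\ge\sum_{|x|\le R}q_x\Big(J_t(\bar\varphi)+\frac\kappa2\,d(\varphi^x,\bar\varphi)^2\Big).\]
Moreover $J_t(\bar\varphi)\ge j_t$, since $\bar\varphi$ consists of subgroups of $U$.

\smallskip
\emph{Conclusion.} Put $q_*=\min_{|x|\le1}q_x>0$. By the triangle inequality,
\[\sum_{|x|\le1}q_x\,d(\varphi^x,\bar\varphi)^2\ge q_*\,\en(\varphi)/2.\]
Combining the above with (\ref{step}), we get
\[\frac{q_*}4\,\en(\varphi)\le\frac{j_{t+1}-j_t+\varepsilon}{\kappa}+\sum_{|x|>R}q_x\,\rho(G_x,U).\]
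The last sum is small for $R$ large. Once $R$, and hence $\kappa$, is fixed, we have $\liminf(j_{t+1}-j_t)\le0$, because $j_t=o(t)$. So a suitable choice of $t$ and $\varepsilon$ makes $\en(\varphi)$ arbitrarily small.
\end{proof}

\section{Proofs of the main results}\label{appli}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\ell(n)=o(n)$. Since $f(n)\ge n\log2$, Proposition \ref{polyprop} shows that $f(n)>n^3$ for all large $n$. The simple random walk satisfies $\E\rho(U,G_{X_t})\le\ell(t)=o(t)$. So Propositions \ref{hardy} and \ref{recur} contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Since $\ell$ is at most linear, Proposition \ref{polyprop} again shows that $f(n)>n^3$ for all large $n$. Conditionally on its $U$-orbit, $X_t$ is uniform. So
\[\E\rho(U,G_{X_t})=\E\log\#(U\cdot X_t)\le\mathsf{H}(X_t)<\infty.\]
The left-hand side is subadditive in $t$, and it is not $o(t)$ by Propositions \ref{hardy} and \ref{recur}. This proves the first statement and the positivity of the asymptotic entropy. For homogeneous chains of finite entropy, positive asymptotic entropy is equivalent to the nontriviality of the Poisson boundary \cite{KW}.
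\end{proof}

\begin{proof}[Proof of Corollary \ref{quot}]
Let $G$ be a non-compact, compactly generated tdlc group with no infinite discrete quotient. By \cite[Theorem A]{CM}, some closed cocompact normal subgroup of $G$ has a quotient in $\SSS$. Subexponential subdegree growth passes to closed compactly generated subgroups (intersect with $U$) and to quotients (take the image of $U$). So by Theorem \ref{main}, $G$ has exponential subdegree growth.
\end{proof}

We now justify the consequences listed in the introduction.

\begin{cor}
Let $\Gamma$ be a finitely generated group and $\Lambda$ a commensurated subgroup of infinite index. Assume that $\log[\Lambda:\Lambda\cap g\Lambda g^{-1}]=o(|g|)$. Then $\Gamma$ has a normal subgroup of infinite index that includes a finite index subgroup of $\Lambda$.
\end{cor}
\begin{proof}
The closure of the image of $\Gamma$ in the symmetric group of $\Gamma/\Lambda$ is a non-compact, compactly generated tdlc group with the same subdegrees. By Corollary \ref{quot}, it has an open normal subgroup of infinite index. Take its inverse image in $\Gamma$.
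\end{proof}

\begin{cor}\label{prim}
Let $\Gamma$ be a vertex-transitive group of automorphisms of a connected locally finite graph, with infinite vertex stabilizers. Assume that $\Gamma$ is primitive on vertices, or is locally primitive. Then the largest orbit of $\Gamma_o$ in the $n$-ball around $o$ has size growing exponentially with $n$.
\end{cor}
\begin{proof}
The closure $G$ of $\Gamma$ is compactly generated, non-discrete and non-compact, with the same subdegrees. Let $N$ be an open normal subgroup of $G$; thus $N_o\neq1$. In the primitive case, $N$ is transitive.

In the locally primitive case we argue as in \cite{BM}. The group $N_o$ acts nontrivially on the neighbors of $o$, since otherwise it would fix all vertices by connectedness. So it acts transitively on them, and $N$ has at most two orbits.

In both cases $N$ has finite index, and Corollary \ref{quot} applies.
\end{proof}

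This covers all primitive groups with finite subdegrees, since their non-diagonal orbital graphs are connected and locally finite. In the locally primitive case, Trofimov's conjecture \cite[\S5.2]{Cor} asks for a Lipschitz embedding of a trivalent tree into the graph. Corollary \ref{prim} gives the exponential growth that this would imply, but not the tree.

\begin{que}\label{open}
Let $G$ be a group in $\SSS$.
\begin{enumerate}
\item Does Theorem \ref{entropy} hold without the assumption on $f$? It would suffice, for the statement on harmonic functions, to show that $G$ is algebraic over a local field whenever $\liminf f(n)/n<\infty$.
\item Is the growth in Theorem \ref{main} achieved, up to a constant factor in the exponent, along the powers of a single element? That is, does $G$ have an element of nontrivial scale?
\end{enumerate}
\end{que}

Theorem \ref{main} also shows that a compactly generated tdlc group of subexponential subdegree growth has no subquotient in $\SSS$. We do not know whether such a group must be elementary; for subexponential volume growth this is a problem of Wesolek \cite{CM2}.

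\end{document}
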